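\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\mathrm{d}}
\newcommand{\bmo}{\mathrm{bmo}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\begin{center}
{\LARGE\textbf{Maximal regularity and Nash equilibria for quadratic parabolic systems under one-sided conditions}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
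We study diagonal parabolic systems with quadratic growth in the gradient, such as the Bellman systems of stochastic differential games. Their large-data theory has relied on two assumptions: a one-sided condition, which bounds the solution, and the two-sided triangular condition of Bensoussan and Frehse, which makes it regular. We show that the second assumption can be removed, in every dimension and for any number of equations. First, we prove a H\"older estimate for all bounded solutions, allowing measurable coefficients in divergence or non-divergence form. Maximal regularity in time-weighted $L^p$ spaces then yields global strong solutions. As a consequence, the associated Markovian systems of backward stochastic differential equations are solvable for every bounded Borel terminal condition. For uniformly continuous terminal conditions and locally Lipschitz generators, the solution is unique among all bounded ones, Markovian or not. Finally, we obtain existence and uniqueness of Nash equilibria for games with quadratic interaction costs whose sum is non-negative.
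\end{abstract}

\section{Introduction}

Parabolic systems with quadratic growth in the gradient arise in stochastic differential games \cite{BF2000,BF2002}, in financial equilibrium \cite{XZ} and in geometry. In probabilistic language, they are the Markovian systems of quadratic backward stochastic differential equations (BSDEs). A single equation is well understood \cite{LSU,Kob}. The case of systems was raised as an open problem by Peng \cite{Peng}, and it requires some structure: a quadratic BSDE system with bounded data may have no solution \cite{FdR}, and bounded smooth solutions of a quadratic parabolic system may develop singularities \cite{CDY}.

The object of this paper is the Cauchy problem
\begin{alignat}{2}
&\partial_t u_i-A(t,x,u):D^2u_i=f_i(t,x,u,\nabla u)\qquad&&\text{in }Q_T,\quad i=1,\dots,N,\label{eq:u}\\
&u(0)=g&&\text{in }\R^d,\label{eq:ic}
\end{alignat}
where $Q_T=(0,T)\times\R^d$, the matrix $A$ is uniformly elliptic, and $f=f(t,x,y,z)$ grows at most quadratically in $z\in\R^{N\times d}$.

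Let us describe the two structural conditions that are commonly imposed on $f$. The first one asks for vectors $v_1,\dots,v_K$ which positively span $\R^N$ and satisfy
\begin{equation}\label{eq:AB}\tag{AB}
v_k\cdot f(t,x,y,z)\le C\big(1+|z|\,|v_k^\top z|\big),\qquad k=1,\dots,K.
\end{equation}
Each $v_k\cdot u$ then obeys a maximum principle, so that $u$ is bounded. This is essentially the weak a priori boundedness condition of Xing and \v{Z}itkovi\'c \cite{XZ}. In a game it holds, for instance, if each player has an action whose cost is bounded above whatever the others do, and the total cost is bounded below. The second condition, due to Bensoussan and Frehse \cite{BF2002}, reads
\begin{equation}\label{eq:BF}\tag{BF}
|f_i(t,x,y,z)|\le C\Big(1+|z|\,|z_i|+\sum_{j<i}|z_j|^2\Big)+o(|z|^2),\qquad i=1,\dots,N,
\end{equation}
possibly after a linear change of unknowns. It is used to prove H\"older continuity. It requires exact cancellations in $f$, and it already fails for simple two-player games (see Remark \ref{rmk:example}).

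Global solvability under both conditions was obtained in \cite{BF2002,XZ}, and Jackson \cite{Jac} extended it to matrices $A$ depending on $u$. The abstract criterion of \cite{XZ} asks for a Lyapunov function with a minimum at the origin, which is constructed there from \eqref{eq:BF}. For Bellman systems satisfying only one-sided conditions, weak solutions were found in \cite{BuF,BBF12}. Beck, Bul\'\i\v{c}ek and Frehse \cite{BBF15} then obtained regularity in every dimension for elliptic systems of this kind, by a blow-up method. As far as we know, regularity for the evolution problem has remained open, and so has the solvability of Markovian BSDE systems under \eqref{eq:AB} and quadratic growth alone.

Our main purpose is to show that \eqref{eq:BF} is not needed. Theorem \ref{thm:holder} gives an interior H\"older estimate for every bounded solution, with measurable coefficients. It holds under a one-sided block-triangular condition which contains both \eqref{eq:AB} and \eqref{eq:BF}. Theorem \ref{thm:global} gives global strong solutions of \eqref{eq:u}--\eqref{eq:ic} under \eqref{eq:AB}. The requirement that the vectors $v_k$ span positively, and not only linearly, cannot be dropped (see Remark \ref{rmk:sharp}).

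We follow the scheme applied by Fornoni \cite{For} to a non-local Cahn-Hilliard tumour growth model, which builds on \cite{Mey,FGG}. One proves boundedness and H\"older continuity by scalar arguments. A time weight then lowers the trace space of maximal regularity below the H\"older class, and this turns the H\"older bound into a strong one. In our problem the difficulty lies in the H\"older bound, because $v_k\cdot u$ is only a subsolution, of an equation with an uncontrolled drift of size $|\nabla u|$. We construct a Lyapunov function $H$ from the one-sided inequalities alone. We then show that, for small $q>0$, the product
\[
\big(\sup v_k\cdot u-v_k\cdot u\big)^q\,H(u)
\]
is, up to lower order terms, a supersolution of an equation \emph{without} drift. Since the vectors span positively, the weak Harnack inequality lowers at least one of the suprema at each scale.

Several ingredients have well-known ancestors. The use of the weak Harnack inequality for systems goes back to Caffarelli \cite{Caf}, and the summation over a finite family of subsolutions comes from Evans--Krylov theory \cite{Eva}. The construction of $H$ is a one-sided variant of the iterated exponentials of \cite{BF2002}. The removal of the drift is an analytic counterpart of Kazamaki's estimates for BMO exponentials \cite{Kaz}, which were combined with Krylov--Safonov theory in \cite{Jac}. An entropy is also used to stabilise one-sided quantities in Bothe's work on Maxwell--Stefan diffusion \cite{Bot}.

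Our second goal is the application to control theory. Theorem \ref{thm:bsde} solves the BSDE system for all bounded Borel terminal conditions, and gives uniqueness among all bounded solutions for uniformly continuous ones. Theorem \ref{thm:game} provides Markovian Nash equilibria, together with a uniqueness statement that includes path-dependent strategies. We do not treat path-dependent data, or games with a controlled discount factor.

The paper is organised as follows. Section \ref{sec:prel} contains the notation, the hypotheses and an approximation of the problem. Section \ref{sec:maxreg} is devoted to the smoothing estimate in weighted spaces. In Section \ref{sec:global} we prove boundedness, H\"older continuity and global existence. Section \ref{sec:games} deals with BSDEs and games.

\section{Preliminaries and existence of approximate solutions}\label{sec:prel}

A matrix $z\in\R^{N\times d}$ has rows $z_i\in\R^d$ and Euclidean norm $|z|$, and $v^\top z=\sum_iv_iz_i$. We use the cylinders
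\begin{gather*}
Q_r=(t_0-r^2,t_0)\times B_r(x_0),\qquad
Q_r^-=\big(t_0-\tfrac34r^2,t_0-\tfrac12r^2\big)\times B_{r/2}(x_0),\\
Q_r^0=[0,r^2)\times B_r(x_0).
\end{gather*}
The symbol $Q_T$ is reserved for the strip. Suprema are essential ones, and $\osc$ is the diameter of the essential range. For an interval $I$ we denote by $\W^p(I)$ the space of functions on $I\times\R^d$ with
\[
\|w\|_{\W^p(I)}=\sup_{x_0\in\R^d}\|w\|_{W^{1,p}(I;L^p(B_1(x_0)))\cap L^p(I;W^{2,p}(B_1(x_0)))}<\infty .
\]
If $p>d+2$, then $w$ and $\nabla w$ are bounded and H\"older continuous, with norms controlled by $\|w\|_{\W^p(I)}$.

Fix $\nu\in(0,1)$. A symmetric matrix $a$ is called \emph{elliptic} if $\nu|\xi|^2\le a\xi\cdot\xi\le\nu^{-1}|\xi|^2$ for all $\xi\in\R^d$. Given a measurable elliptic field $a(t,x)$, we let $\Lc$ be one of the following operators:
\begin{itemize}
\item[(N)] $\Lc w=\partial_tw-a:D^2w$, acting on bounded functions with $\partial_tw,D^2w\in L^{d+1}_{\rm loc}$;
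\item[(D)] $\Lc w=\partial_tw-\operatorname{div}(a\nabla w)$, acting in the sense of distributions on bounded functions with $\nabla w\in L^2_{\rm loc}$.
\end{itemize}
For $\Phi\in C^2(\R^N)$ and a quadruple $(y,z,F,a)$ with $F\in\R^N$, we set
\[
\G\Phi=D\Phi(y)\cdot F-\sum_{i,j}\partial_{ij}\Phi(y)\,az_i\cdot z_j,\qquad \partial\Phi=D\Phi(y)^\top z .
\]
If $\Lc u=F\in L^1_{\rm loc}$ componentwise, we have the chain rule
\begin{equation}\label{eq:chain}
\Lc\Phi(u)=\G\Phi\quad\text{evaluated at }(u,\nabla u,F,a).
\end{equation}
In case (D) it follows by mollifying in time and testing with $D\Phi$ of the mollified function, multiplied by a cut-off.

We shall use the following classical facts on scalar equations.
\begin{itemize}
\item \emph{Growth property.} For every $\delta\in(0,1]$ there is $c_\delta\in(0,1)$, depending only on $d,\nu,\delta$, such that the following holds for $w\ge0$ with $\Lc w\ge0$ and $\mu\ge0$.
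\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} If $w$ is defined in $Q_r$ and $|\{w\ge\mu\}\cap Q_r^-|\ge\delta|Q_r^-|$, then $w\ge c_\delta\mu$ in $Q_{r/2}$.
\item\label{G2} In case (N), if $w$ is continuous in $Q_r^0$ and $w(0,\cdot)\ge\mu$ in $B_r(x_0)$, then $w\ge c_\delta\mu$ in $Q^0_{r/2}$.
\end{enumerate}
Property \ref{G1} is the weak Harnack inequality of Moser--Trudinger in case (D) and of Krylov--Safonov in case (N), see \cite[Chapters VI and VII]{Lie}. Property \ref{G2} follows by comparison with $\mu e^{-\lambda t/r^2}(1-|x-x_0|^2/r^2)^2$, which is a subsolution for large $\lambda=\lambda(d,\nu)$.

\item \emph{Linear theory} \cite{LSU,Lie}. In case (N), let $a$ be uniformly continuous, $h$ bounded and $w_0\in C^2_b(\R^d)$. The problem $\Lc w=h$, $w(0)=w_0$ has a unique solution in $\W^p(0,T)$, $d+2<p<\infty$. Its norm is bounded in terms of the data and of the modulus of continuity of $a$. For some $\beta_0=\beta_0(d,\nu)$, its $C^{\beta_0/2,\beta_0}$ norm is bounded independently of this modulus.

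\item \emph{Gagliardo--Nirenberg inequality.} On a ball $B$ of radius $r$,
\begin{equation}\label{eq:GN}
\|\nabla w\|^2_{L^{2p}(B)}\le C\|w\|_{L^\infty(B)}\|D^2w\|_{L^p(B)}+Cr^{d/p-2}\|w\|^2_{L^\infty(B)} .
\end{equation}
\end{itemize}

Our assumptions on \eqref{eq:u}--\eqref{eq:ic} are the following.
\begin{enumerate}[label=\textbf{A\arabic*.},ref=\textbf{A\arabic*}]
\item\label{A1} $A(t,x,y)$ is elliptic, and it is uniformly continuous on $[0,T]\times\R^d\times\{|y|\le M\}$ for every $M$.
\item\label{A2} $f$ is Borel and continuous in $(y,z)$. For every $M$ there is $C_M$ such that $|f(t,x,y,z)|\le C_M(1+|z|^2)$ for $|y|\le M$.
\item\label{A3} There are $\Lambda_0\ge0$ and vectors $v_1,\dots,v_K$ which span $\R^N$ and have zero sum, such that for every $M$ and $k$
\[
v_k\cdot f(t,x,y,z)\le\Lambda_0(1+|y|)+C_M|z|\,|v_k^\top z|\qquad\text{for }|y|\le M .
\]
\item\label{A4} $g$ is bounded and uniformly continuous.
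\end{enumerate}
Any positively spanning family has zero sum after its elements are multiplied by suitable positive numbers. Thus \eqref{eq:AB} implies \ref{A3}. Note also that, for some $c_*>0$,
\begin{equation}\label{eq:span}
\max_kv_k\cdot y\ge c_*|y|\qquad\text{for all }y\in\R^N .
\end{equation}
The letter $C$ stands for a positive constant whose value may vary, and which never depends on the approximation index $n$ introduced next.

Set $f_n=\min\{1,(n+1-|y|-|z|)^+\}f$. This function is bounded. It satisfies \ref{A2} and \ref{A3} with the same constants as $f$, because the right-hand sides there are non-negative. Let $g_n\in C_b^2$ be mollifications of $g$ converging uniformly to $g$. They inherit the bound and the modulus of continuity of $g$.

\begin{proposition}\label{prop:approx}
Assume \ref{A1}--\ref{A4}. For every $n$, problem \eqref{eq:u}--\eqref{eq:ic} with data $(f_n,g_n)$ has a solution $u_n$ which belongs to $\W^p(0,T)$ for all $p<\infty$.
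\end{proposition}

\begin{proof}
Fix $p>d+2$. For $w\in\W^p(0,T)$, let $Sw$ solve the linear system with matrix $A(t,x,w)$, right-hand side $f_n(t,x,w,\nabla w)$ and datum $g_n$. By the linear theory, $\|Sw\|_{C^{\beta_0/2,\beta_0}}\le R_1$ with $R_1$ independent of $w$. If $w$ satisfies this bound too, then $A(t,x,w)$ has a fixed modulus of continuity, so that $\|Sw\|_{\W^p(0,T)}\le R_2$.

The set of functions satisfying both bounds is convex, invariant under $S$, and compact for the locally uniform convergence of $w$ and $\nabla w$. On this set $S$ is continuous, by dominated convergence and uniqueness for the linear problem. The Schauder--Tychonoff theorem gives a fixed point, and the linear theory places it in $\W^p(0,T)$ for all finite $p$.
\end{proof}

\section{Maximal $L^p_\rho$ regularity}\label{sec:maxreg}

\subsection{Functional framework}

Let $I=(t_1,T)$, $p\in(1,\infty)$ and $\rho\in(1/p,1]$. We write $L^p_\rho(I;X)$ and $W^{1,p}_\rho(I;X)$ for the spaces built on the measure $(t-t_1)^{p(1-\rho)}\de t$, and we put
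\[
E_{2,\rho}(I;D)=W^{1,p}_\rho(I;L^p(D))\cap L^p_\rho(I;W^{2,p}(D)).
\]
Let $\Lc$ be of type (N) with uniformly continuous coefficients, and let $s=2(\rho-1/p)\in(0,1)$. Then every $w\in E_{2,\rho}(I;\R^d)$ satisfies
\begin{equation}\label{eq:MR}
\|w\|_{E_{2,\rho}(I;\R^d)}\le C\big(\|\Lc w\|_{L^p_\rho(I;L^p(\R^d))}+\|w(t_1)\|_{W^{s,p}(\R^d)}\big),
\end{equation}
where $C$ depends only on $d,\nu,p,\rho,T$ and the modulus of continuity of $a$. For the heat operator this is contained in \cite{PS}. After subtracting the caloric extension of $w(t_1)$, the general case follows from the estimates with Muckenhoupt weights in \cite{DK}.

\subsection{The smoothing effect}

The next result adapts the smoothing lemma of \cite{For,Mey} to the whole space.

\begin{lemma}\label{lem:smooth}
Assume \ref{A1}, and let $p>d+2$, $\beta\in(0,1)$, $0<\tau\le T/2$ and $I=(\tau/2,T)$. Suppose that $u\in\W^p(I)$ satisfies
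\[
|\partial_tu-A(t,x,u):D^2u|\le C_0(1+|\nabla u|^2),\qquad \|u\|_{C^{\beta/2,\beta}(\overline I\times\R^d)}\le\delta_\beta .
\]
Then $\|u\|_{\W^p(\tau,T)}\le C$, where $C$ depends only on $d,N,A,C_0,p,\beta,\delta_\beta,\tau$ and $T$.
\end{lemma}

\begin{proof}
Choose $\rho$ with $0<s=2(\rho-1/p)<\beta$. The quantity $X=\sup_{x_0}\|u\|_{E_{2,\rho}(I;B_1(x_0))}$ is finite, and the modulus of continuity of $a=A(t,x,u)$ is controlled by $\delta_\beta$.

Let $\phi\in C_c^\infty(B_2(x_0))$ be a translate of a fixed cut-off, equal to $1$ on $B_1(x_0)$. Then $|\Lc(\phi u)|\le C(1+|\nabla u|^2)\mathbf 1_{B_2(x_0)}$. Since $s<\beta$, we also have $\|\phi u(\tau/2)\|_{W^{s,p}}\le C\delta_\beta$. Hence \eqref{eq:MR} gives
\[
X\le C+C\sup_{x_0}\big\||\nabla u|^2\big\|_{L^p_\rho(I;L^p(B_2(x_0)))} .
\]
Cover $B_2(x_0)$ by balls of radius $r<1$ contained in $B_3(x_0)$, with bounded overlap. On each of them we apply \eqref{eq:GN} to $u(t)$ minus its value at the centre. Summing the $p$-th powers, we get
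\[
\|\nabla u(t)\|^2_{L^{2p}(B_2(x_0))}\le C\delta_\beta r^\beta\|D^2u(t)\|_{L^p(B_3(x_0))}+C_r .
\]
Thus $X\le Cr^\beta X+C_r$, and a small $r$ bounds $X$. The weight is bounded below on $(\tau,T)$, so the claim follows.
\end{proof}

\section{Global strong solutions}\label{sec:global}

\subsection{Boundedness and H\"older continuity}

We begin with the maximum principle.

\begin{proposition}\label{prop:linf}
Assume \ref{A1}--\ref{A4}. There is $M$, depending only on $\|g\|_\infty$, $T$, $\Lambda_0$ and the vectors $v_k$, such that $|u_n|\le M$ for all $n$.
\end{proposition}

\begin{proof}
For fixed $n$, both $u_n$ and $\nabla u_n$ are bounded. By \ref{A3}, the function $w=v_k\cdot u_n$ satisfies $\Lc w\le b\cdot\nabla w+\Lambda_0(1+\|u_n(t)\|_\infty)$ for some bounded field $b$. The maximum principle and \eqref{eq:span} give
\[
c_*\|u_n(t)\|_\infty\le\max_k|v_k|\,\|g\|_\infty+\Lambda_0\int_0^t(1+\|u_n(s)\|_\infty)\,\de s,
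\]
and we conclude by Gronwall's lemma.
\end{proof}

For the H\"older estimate we work under weaker hypotheses. Fix $C_0\ge1$, a function $\kappa:(0,1)\to[1,\infty)$, and an orthogonal decomposition $\R^N=V_1\oplus\dots\oplus V_m$. For each $\ell$, let $\V_\ell$ be a finite set which spans $V_\ell$ and has zero sum. Let $P_\ell$ be the orthogonal projection onto $V_1\oplus\dots\oplus V_\ell$, with $P_0=0$. We consider pairs $(z,F)\in\R^{N\times d}\times\R^N$ such that:
\begin{enumerate}[label=\textbf{B\arabic*.},ref=\textbf{B\arabic*}]
\item\label{B1} $|F|\le C_0(1+|z|^2)$.
\item\label{B2} For all $\ell$, all $v\in\V_\ell$ and all $\eps\in(0,1)$,
\[
v\cdot F\le C_0|z|\big(|v^\top z|+|P_{\ell-1}z|\big)+\eps|z|^2+\kappa(\eps).
\]
\end{enumerate}

\begin{remark}\label{rmk:B}
Under \ref{A2}--\ref{A3} and for $|y|\le M$, the pair $(z,f(t,x,y,z))$ satisfies \ref{B1}--\ref{B2} with $m=1$ and constant $\kappa$. Condition \eqref{eq:BF} is covered by the opposite choice $m=N$, $\V_\ell=\{\pm e_\ell\}$.
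\end{remark}

In the rest of this subsection, a constant is called \emph{structural} if it depends only on $d,N,\nu,M,C_0,\kappa$ and the sets $\V_\ell$.

\begin{lemma}\label{lem:lyap}
There are $H\in C^\infty(\R^N)$ and a structural constant $C_H$ such that
\[
1\le H(y)\le C_H,\qquad|DH(y)|\le C_H,\qquad\G H\ge|z|^2-C_H,
\]
whenever $|y|\le M$, $a$ is elliptic and $(z,F)$ satisfies \ref{B2}.
\end{lemma}

\begin{proof}
List the vectors of $\V_1$, then those of $\V_2$, and so on, as $v_1,\dots,v_K$. Set $s_k=\sum_{j<k}|v_j^\top z|^2$. The vectors listed before an element of $\V_\ell$ span at least the range of $P_{\ell-1}$. Hence \ref{B2} gives a structural $C_1$ with
\begin{equation}\label{eq:ordered}
v_k\cdot F\le C_0|z|\,|v_k^\top z|+C_1|z|s_k^{1/2}+\eps|z|^2+\kappa(\eps).
\end{equation}
We also note that, for $\lambda>0$,
\begin{equation}\label{eq:exp}
\G(e^{\lambda\phi})\le\lambda e^{\lambda\phi}\big(\G\phi-\lambda\nu|\partial\phi|^2\big).
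\end{equation}
By downward induction on $k$, we construct smooth functions $\phi_k$ and constants $B_k$ such that
\begin{equation}\label{eq:induct}
\G\phi_k\le-|z|^2+B_k(1+s_k)\qquad\text{for }|y|\le M.
\end{equation}
For $k=K+1$ we take $\phi_{K+1}=0$, since the $v_j$ span $\R^N$.

Suppose that $\phi=\phi_{k+1}$ is known. Let $\psi=\theta e^{\lambda\phi}$, where $\lambda=C_0^2/(2\nu)$ and $\theta$ is so large that $\theta\lambda e^{\lambda\phi}\ge10$ for $|y|\le M$. By \eqref{eq:exp} and Young's inequality,
\[
\G\psi+C_0|z||\partial\psi|\le\theta\lambda e^{\lambda\phi}\big(\G\phi+\tfrac12|z|^2\big)\le-5|z|^2+B\big(1+s_k+|v_k^\top z|^2\big)
\]
for some $B$. Enlarging $B$, we may also assume that $|\partial\psi|\le B|z|$.

Next let $\chi=\gamma\,v_k\cdot y+\psi$, where $\gamma\ge2$ and $\gamma^2\ge2B^3$. Since $\gamma v_k^\top z=\partial\chi-\partial\psi$, we have
\[
\gamma|v_k^\top z|\le|\partial\chi|+|\partial\psi|,\qquad B|v_k^\top z|^2\le2B|\partial\chi|^2+|z|^2 .
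\]
Using \eqref{eq:ordered} with $\eps=1/\gamma$, we obtain
\begin{align*}
\G\chi&\le C_0|z||\partial\chi|+\gamma C_1|z|s_k^{1/2}+|z|^2+\gamma\kappa(1/\gamma)+\big(\G\psi+C_0|z||\partial\psi|\big)\\
&\le-3|z|^2+C_0|z||\partial\chi|+\gamma C_1|z|s_k^{1/2}+C\big(1+s_k+|\partial\chi|^2\big)\\
&\le-|z|^2+B'\big(1+s_k+|\partial\chi|^2\big).
\end{align*}
Finally, take $\phi_k=\theta'e^{\lambda'\chi}$ with $\lambda'=B'/\nu$ and $\theta'\lambda'e^{\lambda'\chi}\ge1$ for $|y|\le M$. Then \eqref{eq:exp} yields \eqref{eq:induct}.

Since $s_1=0$, the function $H=1+\max_{|y|\le M}\phi_1-\phi_1$ has the required properties.
\end{proof}

From here to the end of the subsection, by a \emph{solution} in a cylinder we mean a function $u$ with $|u|\le M$ and $\Lc u=F$, where $\Lc$ is of type (N) or (D) and $(\nabla u,F)$ satisfies \ref{B1}--\ref{B2} almost everywhere. In the cylinders $Q_r^0$ we consider only type (N), and we require $u$ to be continuous. The next lemma is the key step: it shows that the growth property survives a drift of size $|\nabla u|$.

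\begin{lemma}\label{lem:growth}
There is a structural $q\in(0,1/2]$ with the following property. Let $u$ be a solution in $Q_r$ or in $Q_r^0$, and let $\zeta=Z(u)$ with $Z\in C^2(\R^N)$. Suppose that $\inf\zeta>0$ and
\begin{equation}\label{eq:super}
\Lc\zeta\ge-C_0|\nabla u||\nabla\zeta|-\zeta|\nabla u|^2-b\zeta
\end{equation}
for a constant $b\ge0$ with $(b+C_H)r^2\le1$. Then \ref{G1}, respectively \ref{G2}, holds for $\zeta$, with $c_\delta$ replaced by $\hat c_\delta=(c_\delta/(eC_H))^{1/q}$.
\end{lemma}

\begin{proof}
We write $H$ for $H(u)$, and set $W=\zeta^qH$ and $\varsigma=|\nabla\zeta|/\zeta$. By \eqref{eq:chain},
\[
\zeta^{-q}\Lc W=\Lc H+qH\frac{\Lc\zeta}{\zeta}+q(1-q)H\frac{a\nabla\zeta\cdot\nabla\zeta}{\zeta^2}-2q\frac{a\nabla\zeta\cdot\nabla H}{\zeta}.
\]
Let $C_2=C_0+2C_H/\nu$. Using Lemma \ref{lem:lyap}, \eqref{eq:super} and $H\ge1$, we find
\begin{align*}
\zeta^{-q}\Lc W&\ge|\nabla u|^2-C_H+qH\Big(\frac\nu2\varsigma^2-C_2\varsigma|\nabla u|-|\nabla u|^2-b\Big)\\
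&\ge\Big(1-qC_H\Big(1+\frac{C_2^2}{2\nu}\Big)\Big)|\nabla u|^2-(b+C_H)H .
\end{align*}
We fix $q$ so small that the coefficient of $|\nabla u|^2$ is non-negative. If $t_*$ is the initial time of the cylinder, then $w=e^{(b+C_H)(t-t_*)}W$ satisfies $\Lc w\ge0$ and $\zeta^q\le w\le eC_H\zeta^q$. It remains to apply the growth property to $w$ at the level $\mu^q$.
\end{proof}

\begin{proposition}\label{prop:osc}
For every $\vartheta>0$ there is $r\in(0,1)$, depending only on $\vartheta$ and on structural constants, such that every solution in $Q_1$ satisfies $\osc_{Q_r}u\le\vartheta$. The same holds for solutions in $Q_1^0$, with $Q_r^0$ in place of $Q_r$, if $r$ may also depend on the modulus of continuity of $u(0,\cdot)$.
\end{proposition}

\begin{proof}
We treat both cases together, writing $\mathcal Q_r$ for $Q_r$ or $Q_r^0$. We prove the statement for $P_\ell u$ by induction on $\ell$, the case $\ell=0$ being trivial. Let $\ell\ge1$, $P=P_{\ell-1}$ and $K=\#\V_\ell$, and define
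\[
\omega(r)=\sum_{v\in\V_\ell}\sup_{\mathcal Q_r}v\cdot u .
\]
The vectors of $\V_\ell$ have zero sum. Hence $\omega(r)=\sum_v(\sup_{\mathcal Q_r}v\cdot u-v\cdot u)$ almost everywhere in $\mathcal Q_r$, and each summand is non-negative. In particular $\osc_{\mathcal Q_r}(v\cdot u)\le\omega(r)$ for all $v\in\V_\ell$. As these vectors span $V_\ell$, it suffices to make $\omega(r)$ small.

Fix $\eta\in(0,1)$, and put
\[
\Lambda=\frac{C_0^2}{\nu\eta},\qquad\vartheta'=\frac{\eta}{12C_0\Lambda},\qquad b=\frac{\kappa(\eta/3)+1}{\eta}.
\]
By the inductive hypothesis there is $r_1$ such that $\osc_{\mathcal Q_{r_1}}Pu\le\vartheta'$ and $(b+C_H)r_1^2\le1$. In the case of $Q_r^0$, we further require that $|v|\osc_{B_{r_1}}u(0,\cdot)\le\eta$ for all $v\in\V_\ell$. Let $\bar y$ be in the essential range of $Pu$ on $\mathcal Q_{r_1}$, and set
\[
w_v=v\cdot u+\Lambda|Pu-\bar y|^2 .
\]
In $\mathcal Q_{r_1}$ we have $0\le w_v-v\cdot u\le\eta$ and $|\nabla(v\cdot u)|\le|\nabla w_v|+2\Lambda\vartheta'|\nabla u|$. By \eqref{eq:chain}, \ref{B1}, and \ref{B2} with $\eps=\eta/3$,
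\begin{align*}
\Lc w_v&\le C_0|\nabla u||\nabla w_v|+\Big(4C_0\Lambda\vartheta'+\frac\eta3\Big)|\nabla u|^2
+C_0|\nabla u||P\nabla u|-2\Lambda\nu|P\nabla u|^2+\kappa(\eta/3)+1\\
&\le C_0|\nabla u||\nabla w_v|+\eta|\nabla u|^2+b\eta .
\end{align*}
For $r\le r_1$, consider
\[
\zeta_v=\sup_{\mathcal Q_r}v\cdot u-w_v+2\eta .
\]
In $\mathcal Q_r$ we have $\zeta_v\ge\eta$, so $\zeta_v$ satisfies \eqref{eq:super}. Moreover $\sum_v\zeta_v\ge\omega(r)$.

In the case of $Q_r$, one of the sets $\{\zeta_v\ge\omega(r)/K\}$ therefore fills at least a fraction $1/K$ of $Q_r^-$. In the case of $Q_r^0$, some $v$ satisfies $\zeta_v(0,x_0)\ge\omega(r)/K$, and then $\zeta_v(0,\cdot)\ge\omega(r)/K-2\eta$ in $B_r(x_0)$. In both cases Lemma \ref{lem:growth} gives, for this $v$ and $\hat c=\hat c_{1/K}$,
\[
\zeta_v\ge\hat c\,\big(\omega(r)/K-2\eta\big)\qquad\text{in }\mathcal Q_{r/2}.
\]
Since $v\cdot u\le w_v$, and the other suprema do not increase, we get
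\[
\omega(r/2)\le(1-\hat c/K)\,\omega(r)+4\eta\qquad\text{for all }r\le r_1 .
\]
Iterating, we obtain $\omega(2^{-j}r_1)\le(1-\hat c/K)^jM\sum_v|v|+4K\eta/\hat c$. The constant $\hat c$ does not depend on $\eta$. We conclude by choosing first $\eta$ small and then $j$ large.
\end{proof}

We can now prove our first main result. It involves no continuity of the coefficients, and in case (D) it applies to every bounded weak solution.

\begin{theorem}\label{thm:holder}
There are $\beta=\beta(d,N,\nu)\in(0,1)$ and a structural $C$ with the following property. Let $\Lc$ be of type \emph{(N)} or \emph{(D)} and $R\le1$. Suppose that $\Lc u=F$ and $|u|\le M$ in $Q_R$, and that $(\nabla u,F)$ satisfies \ref{B1}--\ref{B2} almost everywhere. Then
\[
\osc_{Q_r}u\le C(r/R)^\beta\qquad\text{for }0<r\le R .
\]
In particular, $u$ is locally H\"older continuous.
\end{theorem}

\begin{proof}
Conditions \ref{B1}--\ref{B2} are preserved by the parabolic rescaling from $Q_R$ to $Q_1$, so we may assume that $R=1$. Put $\Lambda=C_0/\nu$ and $c=c_{1/(2N)}/(2N)$. Proposition \ref{prop:osc} gives a structural $r_*$ such that $2\Lambda\osc_{Q_{r_*}}u\le c$.

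For $r\le r_*$ let $o=\osc_{Q_r}u$ and $\omega(r)=\sum_i\osc_{Q_r}u_i\ge o$. Let $\bar y$ be in the essential range of $u$ on $Q_r$. For $v\in\{\pm e_1,\dots,\pm e_N\}$, the function $w_v=v\cdot u+\Lambda|u-\bar y|^2$ satisfies
\[
\Lc w_v\le C_0(1+2\Lambda o)(1+|\nabla u|^2)-2\Lambda\nu|\nabla u|^2\le2C_0\qquad\text{in }Q_r .
\]
Therefore the $2N$ functions
\[
\zeta_v=\sup_{Q_r}v\cdot u-w_v+\Lambda o^2+2C_0(t-t_0+r^2)
\]
are non-negative supersolutions, and their sum is at least $\omega(r)$. By \ref{G1}, one of them is at least $c\,\omega(r)$ in $Q_{r/2}$. Hence
\[
\omega(r/2)\le(1-c)\,\omega(r)+\Lambda o^2+2C_0r^2\le(1-c/2)\,\omega(r)+2C_0r^2 .
\]
The claim follows by iteration, for any $\beta\in(0,1)$ with $2^{-\beta}>1-c/2$.
\end{proof}

\subsection{Global existence}

Combining the H\"older estimate with the smoothing effect, we obtain our second main result.

\begin{theorem}\label{thm:global}
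Assume \ref{A1}--\ref{A4}. Then \eqref{eq:u}--\eqref{eq:ic} has a solution $u$ which is bounded and uniformly continuous on $[0,T]\times\R^d$. For all $p\in(d+2,\infty)$ and $\tau\in(0,T/2]$ it satisfies
\begin{equation}\label{eq:strong}
\|u\|_{L^\infty(Q_T)}\le M,\qquad\|u\|_{\W^p(\tau,T)}\le C_{p,\tau},
\end{equation}
where $M$ and $C_{p,\tau}$ depend on $g$ only through $\|g\|_\infty$. If $A$ and $f$ are locally H\"older continuous, then $u$ is a classical solution for $t>0$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:linf} and Remark \ref{rmk:B}, each $u_n$ is a solution in the sense of the previous subsection, with $a=A(t,x,u_n)$ and with constants independent of $n$. Theorem \ref{thm:holder} bounds $u_n$ in $C^{\beta/2,\beta}([\tau/2,T]\times\R^d)$. Lemma \ref{lem:smooth} then gives \eqref{eq:strong} for $u_n$.

The $g_n$ have a common modulus of continuity, so the second part of Proposition \ref{prop:osc} controls the oscillation of $u_n$ near $t=0$. If $T<1$, we apply it after a fixed parabolic rescaling. Together with the H\"older bounds, this shows that $(u_n)$ is uniformly equicontinuous on $[0,T]\times\R^d$.

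Along a subsequence, $u_n\to u$ locally uniformly in $[0,T]\times\R^d$. For $t>0$, the gradients converge locally uniformly, while $\partial_tu_n$ and $D^2u_n$ converge weakly in $L^p_{\rm loc}$. By \eqref{eq:strong}, $f_n(\cdot,u_n,\nabla u_n)=f(\cdot,u_n,\nabla u_n)$ on $(\tau,T)\times\R^d$ for large $n$. We can thus pass to the limit in \eqref{eq:u}, \eqref{eq:ic} and \eqref{eq:strong}. The last assertion follows from interior Schauder estimates.
\end{proof}

\begin{remark}\label{rmk:sharp}
It is not enough in \ref{A3} that the vectors $v_k$ span $\R^N$. Take $d=1$, $N=2$, $A=1$ and $f=(z_1^2-z_2^2,\,2z_1z_2)$. The inequality in \ref{A3} holds for $e_1$, $e_2$ and $-e_2$. As in \cite{PSv}, $u$ is a solution exactly when $\psi=e^{u_1+iu_2}$ solves the heat equation. Choose
\[
\psi=e^{-t}\cos x+i\big(1+2e^{-4t}\cos2x\big).
\]
For $t<T_*=\frac14\log2$, this is a non-vanishing function of $(t,\cos x)\in[0,T_*)\times[-1,1]$, so it has a smooth periodic logarithm. However $\psi(T_*,\pi/2)=0$, so that $u_1$ blows up at time $T_*$.
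\end{remark}

\section{Backward equations and stochastic differential games}\label{sec:games}

Let $W$ be a $d$-dimensional Brownian motion with its augmented filtration, and let $\E_t$ denote conditional expectation. Let $\sigma(t,x)$ be uniformly continuous and Lipschitz in $x$, with $a=\frac12\sigma\sigma^\top$ elliptic. We denote by $X$ the solution of $\de X=\sigma(t,X)\de W$, $X_0=x_0$.

A progressively measurable process $Z$ belongs to $\bmo$ if
\[
\|Z\|^2_\bmo=\sup_\tau\Big\|\E_\tau\int_\tau^T|Z|^2\de s\Big\|_\infty<\infty,
\]
where $\tau$ ranges over stopping times. We recall three facts from \cite[Chapters 2 and 3]{Kaz}.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} $\E_t\big(\int_t^T|Z|^2\de s\big)^2\le2\|Z\|_\bmo^4$.
\item\label{K2} If $\gamma\in\bmo$, the stochastic exponential of $\int\gamma\cdot\de W$ defines an equivalent probability $\mathbb Q$. There are $r<\infty$ and $C$, depending only on $\|\gamma\|_\bmo$, such that $\E_t^{\mathbb Q}|\xi|\le C(\E_t|\xi|^r)^{1/r}$ for all $\xi$.
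\item\label{K3} The class $\bmo$ is the same under $\mathbb Q$ as under the original probability.
\end{enumerate}

\subsection{Systems of BSDEs}

We consider the system
\begin{equation}\label{eq:bsde}
Y_t=g(X_T)+\int_t^Tf(s,X_s,Y_s,Z_s)\,\de s-\int_t^TZ_s\,\de X_s .
\end{equation}
Replacing $Z$ with $Z\sigma$ gives the usual form of the equation and does not affect our hypotheses. A \emph{bounded solution} consists of a bounded, continuous, adapted $Y$ and a progressively measurable $Z$ with $\int_0^T|Z|^2\de s<\infty$ almost surely. For uniqueness we will also assume that
\begin{enumerate}[label=\textbf{A\arabic*.},ref=\textbf{A\arabic*},start=5]
\item\label{A5} for $|y|,|y'|\le M$ and all $(t,x,z,z')$,
\begin{multline*}
|f(t,x,y,z)-f(t,x,y',z')|\\
\le C_M(1+|z|+|z'|)|z-z'|+C_M(1+|z|^2+|z'|^2)|y-y'| .
\end{multline*}
\end{enumerate}

\begin{lemma}\label{lem:bsde}
Assume \ref{A2}--\ref{A3}. Let $\de Y=-f(t,X,Y,Z)\de t+Z\de X$ and $|Y|\le M$ on $[0,s]$, where $s\le T$. There are $C$ and $r$, independent of $(Y,Z)$ and $s$, such that $\|Z\mathbf 1_{[0,s]}\|_\bmo\le C$ and
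\begin{equation}\label{eq:key}
|Y_t-c|\le C\big(\E_t|Y_s-c|^r\big)^{1/r}+C(s-t)
\end{equation}
for all $t\le s$ and all bounded $\mathcal F_t$-measurable vectors $c$.
\end{lemma}

\begin{proof}
By It\^o's formula, the drift of $H(Y)$ is $-\G H\le-|Z|^2+C_H$. As $H(Y)$ is bounded, localisation gives the $\bmo$ estimate.

By \ref{A3}, we have $v_k\cdot f\le C+\gamma_k\cdot v_k^\top Z$ for a process $\gamma_k$ with $|\gamma_k|\le C_M|Z|$. Let $\mathbb Q_k$ be the probability associated with $\sigma^{-1}\gamma_k\mathbf 1_{[0,s]}$ in \ref{K2}. Under $\mathbb Q_k$, the process $v_k\cdot Y_t+Ct$ is a bounded local submartingale. Therefore
\[
v_k\cdot(Y_t-c)\le\E_t^{\mathbb Q_k}\big[v_k\cdot(Y_s-c)\big]+C(s-t),
\]
and \eqref{eq:key} follows from \ref{K2} and \eqref{eq:span}.
\end{proof}

\begin{theorem}\label{thm:bsde}
Assume \ref{A2}--\ref{A3}, and let $g$ be bounded and Borel. Then \eqref{eq:bsde} has a bounded solution with $Z\in\bmo$ and $(Y_t,Z_t)=(U,\nabla U)(t,X_t)$ for $t<T$, where $U\in\W^p(0,T')$ for all $T'<T$ and $p<\infty$. If moreover \ref{A4} and \ref{A5} hold, this is the only bounded solution.
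\end{theorem}

\begin{proof}
Suppose first that $g$ satisfies \ref{A4}. After reversing time, Theorem \ref{thm:global} gives a bounded, uniformly continuous solution of
\begin{equation}\label{eq:back}
\partial_tU+a:D^2U+f(t,x,U,\nabla U)=0
\end{equation}
with $U(T)=g$. By the It\^o--Krylov formula \cite[Section 2.10]{Kry}, the pair $(U,\nabla U)(t,X_t)$ satisfies the differential form of \eqref{eq:bsde} for $t<T$. Lemma \ref{lem:bsde} gives $Z\in\bmo$, and letting $t\to T$ we obtain \eqref{eq:bsde}.

For a general $g$, set $\xi=g(X_T)$. Choose uniformly continuous $g_j$ with $|g_j|\le\|g\|_\infty$ and $g_j(X_T)\to\xi$ almost surely. By \eqref{eq:strong}, a subsequence of the corresponding solutions $U_j$ converges to a bounded solution $U$ of \eqref{eq:back} on $[0,T)$. As before, $U$ defines a pair $(Y,Z)$ on $[0,T)$ with $Z\in\bmo$, so $Y_t$ has a limit as $t\to T$. We apply \eqref{eq:key} to $U_j(t,X_t)$, with $s=T$ and $c=\E_t\xi$, and let $j\to\infty$. This gives
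\[
\E|Y_t-\E_t\xi|^r\le C\,\E|\xi-\E_t\xi|^r+C(T-t)^r .
\]
The right-hand side vanishes as $t\to T$. Hence $Y_t\to\xi$, and existence is proved.

Assume now \ref{A4} and \ref{A5}. Let $(Y,Z)$ be the solution built in the first paragraph, and let $(Y',Z')$ be any bounded solution. We show that, for some $\delta>0$ independent of $s$, the equality $Y_s=Y'_s$ implies $Y=Y'$ on $J=[s-\delta,s]\cap[0,T]$. Starting from $s=T$, this proves uniqueness in finitely many steps. Below, $t\in J$ and $o(1)$ is a deterministic quantity which tends to $0$ with $\delta$, uniformly in $s$.

Since $U$ is bounded and uniformly continuous and $\sigma$ is bounded, all conditional moments of $\sup_{t\le t'\le s}|Y_{t'}-Y_t|$ given $\mathcal F_t$ are $o(1)$. We use this in two ways. First, \eqref{eq:key} for $Y'$ with $c=Y_t$ shows that $D=Y'-Y$ satisfies $\|D\|_{L^\infty(J)}=o(1)$, where the norm is also taken over the probability space. Second, It\^o's formula for $|Y_{t'}-Y_t|^2$, together with \ref{A2} and \ref{K1}, gives
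\[
2\nu\,\E_t\int_t^s|Z|^2\le\E_t|Y_s-Y_t|^2+C\,\E_t\Big[\sup_{t\le t'\le s}|Y_{t'}-Y_t|\int_t^s(1+|Z|^2)\Big]=o(1).
\]
We finish with a smallness argument in the spirit of \cite{Tev}. By \ref{A5} and Young's inequality,
\[
2|D|\,|f(\cdot,Y',Z')-f(\cdot,Y,Z)|\le(\nu+C|D|)|Z'-Z|^2+C(1+|Z|^2)|D|^2 .
\]
For small $\delta$ we have $C|D|\le\nu$ on $J$. It\^o's formula for $|D|^2$ then yields
\[
|D_t|^2\le C\|D\|_{L^\infty(J)}^2\,\E_t\int_t^s(1+|Z|^2)=o(1)\|D\|_{L^\infty(J)}^2 .
\]
Thus $D=0$ on $J$ if $\delta$ is small, and consequently $Z'=Z$ there.
\end{proof}

\subsection{Nash equilibria}

Consider $N$ players, where player $i$ takes actions in a closed subset $\mathcal A_i\ni0$ of a Euclidean space. A strategy profile $\alpha=(\alpha_1,\dots,\alpha_N)$ is \emph{admissible} if it belongs to $\bmo$ and takes values in $\prod_i\mathcal A_i$. Let $\mathbb P^\alpha$ be the probability associated with $\sigma^{-1}b(t,X,\alpha)$ in \ref{K2}, under which $X$ has drift $b(t,X,\alpha)$. Player $i$ minimises
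\[
J_i(\alpha)=\E^\alpha\Big[g_i(X_T)+\int_0^TL_i(t,X_t,\alpha_t)\,\de t\Big].
\]
An admissible profile is a \emph{Nash equilibrium} if no player can lower their cost by an admissible change of their own component. We set $h_i(t,x,z,\alpha)=z_i\cdot b(t,x,\alpha)+L_i(t,x,\alpha)$, and assume the following.
\begin{enumerate}[label=\textbf{C\arabic*.},ref=\textbf{C\arabic*}]
\item\label{C1} The functions $b$ and $L_i$ are Borel and continuous in $\alpha$, with $|b|\le C(1+|\alpha|)$ and $|L_i|\le C(1+|\alpha|^2)$. The function $g$ is bounded and Borel.
\item\label{C2} There is a Borel map $\hat\alpha(t,x,z)$, continuous in $z$ and with $|\hat\alpha|\le C(1+|z|)$, which is a Nash point of $(h_1,\dots,h_N)$. This means that each $\hat\alpha_i$ minimises $h_i$ over $\mathcal A_i$ when the other components are kept equal to those of $\hat\alpha$.
\item\label{C3} $L_i(t,x,\alpha)\le C$ whenever $\alpha_i=0$, and $\sum_i\lambda_iL_i\ge-C$ for some constants $\lambda_i>0$.
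\end{enumerate}
We define $f_i(t,x,z)=h_i(t,x,z,\hat\alpha(t,x,z))$.

\begin{theorem}\label{thm:game}
Assume \ref{C1}--\ref{C3}. Then the game has a Nash equilibrium of the form $\alpha^*_t=\hat\alpha(t,X_t,\nabla U(t,X_t))$. Suppose in addition that \ref{A4} and \ref{A5} hold, and that the Nash point in \ref{C2} is unique for every $(t,x,z)$. Then $\alpha^*$ is the only admissible Nash equilibrium, up to null sets.
\end{theorem}

\begin{proof}
Clearly $f$ satisfies \ref{A2}. Comparing $\hat\alpha_i$ with the action $0$, and using both parts of \ref{C3}, we get
\[
f_i\le C+C(1+|z|)|z_i|,\qquad-\sum_i\lambda_if_i\le C+C(1+|z|)\Big|\sum_i\lambda_iz_i\Big| .
\]
Since $|v^\top z|\le1+|v||z||v^\top z|$, hypothesis \ref{A3} holds with $v_i=\lambda_ie_i$ and $v_{N+1}=-\sum_i\lambda_ie_i$.

Suppose that $\alpha$ is admissible, $Y$ is bounded, $Z\in\bmo$ and
\begin{equation}\label{eq:value}
\de Y_i=-h_i(t,X,Z,\alpha)\,\de t+Z_i\cdot\de X,\qquad Y_T=g(X_T).
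\end{equation}
By Girsanov's theorem and \ref{K3}, every admissible $\alpha'$ then satisfies
\begin{equation}\label{eq:verif}
J_i(\alpha')=Y_{i,0}+\E^{\alpha'}\int_0^T\big[h_i(t,X,Z,\alpha')-h_i(t,X,Z,\alpha)\big]\de t .
\end{equation}
The solution given by Theorem \ref{thm:bsde} satisfies \eqref{eq:value} with $\alpha=\alpha^*$, which is admissible by \ref{C2}. Hence \eqref{eq:verif} and \ref{C2} show that $\alpha^*$ is a Nash equilibrium.

Conversely, let $\alpha$ be a Nash equilibrium, and put $Y_{i,t}=\E_t^\alpha[g_i(X_T)+\int_t^TL_i\,\de s]$. By \ref{K3} and \ref{K1}, $Y$ is bounded and $Y_i+\int_0^\cdot L_i\,\de s$ is a BMO martingale under $\mathbb P^\alpha$. Martingale representation and \ref{K3} give $Z\in\bmo$ such that \eqref{eq:value} holds.

Fix $i$ and $\bar\alpha\in\mathcal A_i$. Let $\alpha'$ be obtained by replacing $\alpha_i$ with $\bar\alpha$ on the set where this strictly lowers $h_i(t,X,Z,\cdot)$. This profile is admissible, and \eqref{eq:verif} shows that the set must be null, since otherwise $J_i(\alpha')<J_i(\alpha)$. Letting $\bar\alpha$ range over a countable dense subset of $\mathcal A_i$, we see that $\alpha_t$ is a Nash point almost everywhere. Thus $\alpha_t=\hat\alpha(t,X_t,Z_t)$, and $(Y,Z)$ is a bounded solution of \eqref{eq:bsde}. By Theorem \ref{thm:bsde}, $\alpha=\alpha^*$.
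\end{proof}

\begin{remark}\label{rmk:quadratic}
Take unconstrained actions and
\[
b=b_0+\sum_iB_i\alpha_i,\qquad L_i=l_i+L_i^0,\qquad L_i^0=\frac12\alpha_i\cdot M_{ii}\alpha_i+\sum_{j\ne i}\alpha_i\cdot M_{ij}\alpha_j .
\]
Here all coefficients are bounded Borel functions of $(t,x)$, and the $M_{ii}$ are symmetric and uniformly positive definite. Assume only that $\sum_i\lambda_iL_i^0\ge0$ for some constants $\lambda_i>0$, so that \ref{C3} holds. The Nash points are the solutions of $\sum_jM_{ij}\alpha_j=-B_i^\top z_i$. This linear system is uniformly invertible, because
\[
\sum_{i,j}\lambda_i\,\alpha_i\cdot M_{ij}\alpha_j=\sum_i\lambda_iL_i^0+\frac12\sum_i\lambda_i\,\alpha_i\cdot M_{ii}\alpha_i\ge c|\alpha|^2 .
\]
Hence \ref{C2} and \ref{A5} hold, and the Nash point is unique. For every bounded uniformly continuous $g$, such a game has exactly one admissible Nash equilibrium, and this equilibrium is Markovian.
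\end{remark}

\begin{remark}\label{rmk:example}
These games need not satisfy \eqref{eq:BF} in any linear coordinates. Let $N=d=2$ and $\alpha_i=(r_i,s_i)\in\R^2$, with
\[
b=\alpha_1+\alpha_2,\qquad L_1=\tfrac12|\alpha_1|^2+\tfrac12s_1s_2,\qquad L_2=\tfrac12|\alpha_2|^2+\tfrac14s_1s_2 .
\]
Then $L_1+L_2\ge0$, so Remark \ref{rmk:quadratic} applies. The generator $f$ is homogeneous of degree two. If \eqref{eq:BF} held after a linear change of unknowns, its first line would give $v\ne0$ such that $v\cdot f=0$ whenever $v^\top z=0$. On this set $v\cdot f=v\cdot L(\hat\alpha)$, where
\[
z_1=-\big(r_1,\,s_1+\tfrac12s_2\big),\qquad z_2=-\big(r_2,\,s_2+\tfrac14s_1\big).
\]
Taking $s=0$ and $r=(v_2,-v_1)$ gives $v_1v_2(v_1+v_2)=0$. Up to a factor, $v$ is then $(1,0)$, $(0,1)$ or $(1,-1)$. Now take $r=0$ and, respectively, $s=(1,-2)$, $(-4,1)$ or $(2,3)$. In each case $v^\top z=0$, while $v\cdot L$ equals $-\frac12$, $-\frac12$ and $-1$. This is a contradiction.
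\end{remark}

\end{document}
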